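\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\A}{{\mathbb A}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\RG}{{\mathrm R}\Gamma}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{\bf Algebraic $h$-cobordisms \\ and stable birational types}
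\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth rational complex variety $W$ and a projective morphism $W \to \aone$ such that the inclusion of a general fiber is an $\aone$-weak equivalence, although only countably many fibers lie in any one stable birational class. Asok and Morel expected $\aone$-weakly equivalent smooth proper varieties to be birational. Our examples show that even $\aone$-$h$-cobordant, retract rational varieties need not be stably birational. They also show that a smooth projective variety that is not stably rational can have the $\aone$-homotopy type of a smooth rational variety. The proof rests on a vanishing theorem for local systems of strictly $\aone$-invariant sheaves on curves of genus one, and on the motivic volume.
\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Function fields and $\aone$-homotopy types}
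\label{s:introduction}
In this paper we ask how much of the function field of a smooth proper variety is recorded by its $\aone$-homotopy type in the sense of \cite{MV}. The question comes from the program of Asok and Morel \cite{AM} to classify such varieties by an analog of surgery theory. They expected that $\aone$-weakly equivalent smooth proper varieties are birational, and they proposed to organize homotopy types according to their function fields \cite[\S 5.5]{AM}. We show that the homotopy type does not determine the function field even after adjoining variables.

\subsubsection*{What a homotopy type remembers}
There was good evidence for the expectation. The homotopy type of a smooth proper variety determines its sets of $R$-equivalence classes over finitely generated separable extensions \cite[Theorem 2.4.3]{AM}, its unramified cohomology \cite{Asok} and its motive. It therefore carries most classical obstructions to stable rationality. Fiammengo and L\"uders \cite{FL} have recently shown that, even for rationally connected varieties, $\aone$-connectedness is a stronger condition than the existence of a decomposition of the diagonal.

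The basic geometric source of weak equivalences is the notion of an {\em $\aone$-$h$-cobordism} \cite[Definition 3.1.1]{AM}. This is a smooth variety $W$ with a proper surjective morphism to $\aone$, whose fibers over $0$ and $1$ are smooth and include into $W$ by $\aone$-weak equivalences. Other fibers may be singular. The examples in \cite{AM,AKW} arise by moving the center of a blow-up or by deforming a locally trivial bundle. Neither operation changes the birational class.

\subsubsection*{Exotic $h$-cobordisms}
Our main result is the following.

\begin{thmintro}[see Proposition \ref{prop:rational} and Theorems \ref{thm:cobordism} and \ref{thm:variation}]
\label{thm:main}
There exist a smooth rational complex variety $W$ of dimension $36$ and a projective surjective morphism $W \to \aone$, with fibers $X_t$, having the following properties.
\begin{itemize}
\item[i)] For all but finitely many $t \in \cplx$, the fiber $X_t$ is a smooth retract rational variety, and the inclusion $X_t \hookrightarrow W$ is an $\aone$-weak equivalence.
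\item[ii)] Each stable birational class contains $X_t$ for at most countably many $t$.
\end{itemize}
\end{thmintro}

An affine change of the coordinate $t$ makes $W$ an $\aone$-$h$-cobordism between any two of the fibers in (i). Multiplying by projective spaces, we obtain the following consequences.

\begin{corintro}
\label{cor:main}
The following statements hold over $\cplx$ for every $d \geq 35$.
\begin{itemize}
\item[i)] There are uncountably many smooth projective $\aone$-connected varieties of dimension $d$, any two of which are $\aone$-$h$-cobordant, and no two of which are stably birational.
\item[ii)] There is a smooth projective variety of dimension $d$ that is not stably rational, but is $\aone$-weakly equivalent to a smooth rational variety.
\end{itemize}
\end{corintro}

By \cite{LL}, the class of a smooth projective variety in the Grothendieck ring of varieties is therefore not an $\aone$-homotopy invariant, even modulo the class of $\aone$. Moreover, any property of $\aone$-homotopy types that holds for all smooth rational varieties also holds for the very general $X_t$, which is not stably rational.

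\begin{remintro}
The rational variety in Corollary \ref{cor:main}(ii) is not proper. We do not know whether it can be chosen proper. The other question about rationality recorded in \cite{AM}, whether $\aone$-connected smooth proper varieties are retract rational, is not addressed here.
\end{remintro}

\subsubsection*{Invisible singularities and three fibrations in tori}
Two recent constructions enter the proof. Corr\^ea and Koll\'ar \cite{CK} (see also \cite{CKSW}) twist the smoothing $y^2 + w^3 = t$ of a cusp by a translation of order $6$ on an abelian variety. This kills the integral homology of the vanishing cycles. Their fibers have finite \'etale covers with an abelian factor, and are not $\aone$-connected. Gong, Liang and Xu \cite{GLX} construct a retract rational complex variety that is not stably rational, by degenerating a fibration in retract rational tori and applying the motivic volume of Nicaise and Shinder \cite{NS}. Using the volume to prove that a stable birational type varies is an idea of Shinder \cite{Shinder}.

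The main new task is to produce an {\em unstable} $\aone$-weak equivalence. Roughly, $X_t$ lies over a rational variety with equation
\[
x_1 + x_2 + x_3 = h + t,
\]
where $h$ is a twisted form of $y^2 + w^3$. To each coordinate $x_j$ we attach a fibration in retract rational tori. If any one of the three fibrations is forgotten, its coordinate absorbs $t$ and the family becomes trivial, much as the Borromean rings fall apart when one ring is removed. Together with retract rationality, this confines the homotopy theoretic difference between $X_t$ and $W$ to a closed subset of codimension $3$.

The $\aone$-fundamental group does not see such a subset. Cohomology with supports in it is governed by contracted sheaves, which have transfers. For these sheaves we prove a motivic form of the Corr\^ea--Koll\'ar cancellation, with twisted coefficients. On the other hand, a variety $\{h = v - t\}$ that is not uniruled survives in the motivic volume of $X_t$, and it varies with $t$.

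\subsubsection*{Conventions and notation}
We write $k = \bigcup_N \cplx((\varepsilon^{1/N}))$ and $\mathfrak o$ for the valuation ring of $k$. Since $k$ is abstractly isomorphic to $\cplx$, it suffices to prove Theorem \ref{thm:main} over $k$. A complex variety and its base change to $k$ are denoted by the same letter. {\em Almost all} means all but finitely many.

Cohomology, and torsors under sheaves of groups, refer to the Nisnevich topology. Torsors under finite groups are \'etale. We write $\RG_T$ for cohomology with supports in $T$, or in the preimage of $T$. Appendix \ref{s:sheaves} defines local systems and lists the results (M1)--(M5) of Morel that we use. Appendix \ref{s:choices} records the order in which our choices are made.

\section{Local systems on curves of genus one}
\label{s:curves}
In this section $p$ is $2$ or $3$. Lemma \ref{lem:descent} gives Galois descent for contracted sheaves. Proposition \ref{prop:isogeny} shows that a certain isogeny of degree $p$ does not change twisted cohomology once $p$ is inverted. Proposition \ref{prop:family} is the relative version used in \S \ref{s:cobordism}.

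\subsection{Descent along Kummer covers}
\begin{lem}
\label{lem:descent}
Let $\cA$ be a local system on $S$ whose fiber $A = A'_{-1}$ is a contracted sheaf on which $p$ is invertible. For every $\mu_p$-torsor $S' \to S$, we have $H^i(S,\cA) = H^i(S',\cA)^{\mu_p}$.
\end{lem}

\begin{proof}
Finite push-forward is exact, so we may assume that $S$ is Henselian local, $\cA = A$, $i = 0$, and $S' = \{y^p = u\} \subset \aone_S$. We use the geometric transfer of \cite[Chapter 4]{Morel},
\[
\operatorname{tr}: A(S') \cong H^1_{S'}(\pone_S,A') \longrightarrow H^1(\pone_S,A') \cong A(S),
\]
where the first isomorphism is given by the equation $y^p - u$. The composite $\operatorname{tr} \circ \operatorname{res}$ is the pull-back along the self-map $y^p - u$ of $\pone_S$. This map is homotopic to $y^p$, so the composite is $p$ by (M4).

After base change to $S'$, the divisor $S'$ splits into $p$ sections. Comparing their equations with $y^p - u$, and using that constants are squares, gives
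\[
\operatorname{res} \circ \operatorname{tr} = \langle y^{p-1} \rangle \sum_{\zeta \in \mu_p} \zeta^*.
\]
Finally $p\langle y^{p-1} \rangle = p$. For $p = 2$, this follows from $\langle y \rangle + \langle -y \rangle = 1 + \langle -1 \rangle$.
\end{proof}

\subsection{Two isogenies}
Put $f_2(a) = a(a^2 - 1)$ and $f_3(a) = a(a-1)$. Let $E$ be the smooth projective curve $b^p = f_p(a)$, which has genus one. Let $D \subset E$ be the ramification locus of $a: E \to \pone$. Adjoining a $p$-th root of $a$ gives an \'etale cover $\tilde E \to E$, and we write $\tilde D$ for the preimage of $D$.

\begin{prop}
\label{prop:isogeny}
Let $K/k$ be finitely generated. Let $\cA$ be a local system on $E_K$ that is trivial on $(E \setminus D)_K$, and whose fiber $A$ is a contracted sheaf on which $p$ is invertible. Then $\RG(E_K,\cA) \to \RG(\tilde E_K,\cA)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
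We drop $K$ from the notation. The cover $\tilde E \to \pone$ has Galois group $\mathsf G = \mu_p \times \mu_p$. Let $\mathsf H \subset \mathsf G$ be the group of $\tilde E \to E$. For a $\Z[1/p][\mathsf H]$-module $N$, let $N^\flat$ be the kernel of averaging over $\mathsf H$. By Lemma \ref{lem:descent}, we must show that $H^*(\tilde E,\cA)^\flat = 0$. At each $q \in D$ fix a uniformizer $\varpi_q$ defined over $k$, and use it also at the points of $\tilde D$ above $q$.

\smallskip
\noindent{\em Step 1: constant coefficients.} Let $I$ run through the $p$ subgroups of order $p$ in $\mathsf G$ other than $\mathsf H$. For a $\Z[1/p][\mathsf G]$-module $N$ we have $N^\flat = \bigoplus_I (N^I)^\flat$. The quotients $\tilde E/I$ are the curves
\[
\theta^2 = a,\ \frac{a-1}{a+1} \quad (p = 2), \qquad\qquad \theta^3 = a,\ a - 1,\ \frac{a-1}{a} \quad (p = 3).
\]
Each is a projective line on which $\mathsf H$ acts by scaling $\theta$. The image of $\tilde D$ in $\tilde E/I$ consists of $0$, $\infty$ and a finite set $D_I \subset k^*$. The points of $\tilde D$ with stabilizer $I$ map bijectively onto $D_I$, with ramification index $p$. These subsets partition $\tilde D$.

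We have $H^1(\gm \setminus D_I,A) = 0$, and residues give an exact sequence
\[
0 \longrightarrow A(\gm) \longrightarrow A(\gm \setminus D_I) \longrightarrow A_{-1}(K)^{D_I} \longrightarrow 0,
\]
split by $(m_\alpha) \mapsto \sum [\theta - \alpha] m_\alpha$. The action of $\mathsf H$ on $A(\gm)$ is trivial on the subgroup $A(K)$ and on the quotient $A_{-1}(K)$. It is therefore trivial, because $p$ is invertible. Thus residues identify $A(\gm \setminus D_I)^\flat$ with $(A_{-1}(K)^{D_I})^\flat$. Elements of this group have no residue at the fixed points $0$ and $\infty$. Pulling back to $\tilde E$ multiplies their other residues by $p$.

Applying Lemma \ref{lem:descent} to each $I$ and summing, we find that $H^1(\tilde E \setminus \tilde D,A)^\flat = 0$, and that the residue map
\[
\partial: A(\tilde E \setminus \tilde D)^\flat \longrightarrow (A_{-1}(K)^{\tilde D})^\flat
\]
is bijective. Its inverse is obtained from the above splittings and the projector onto the $\flat$-part. It therefore has the form
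\begin{equation}
\label{eqn:inverse}
\partial^{-1}(m) = \sum_l [e_l]\, \ell_l(m),
\end{equation}
where the $e_l$ are finitely many units on $\tilde E \setminus \tilde D$ defined over $k$, and $\ell_l(m)$ is a $\Z[1/p]$-linear combination of the components of $m$.

\smallskip
\noindent{\em Step 2: the twisted residue.} Let $\Gamma$ be the structure group of $\cA$, and trivialize its torsor on $E \setminus D$. Restrict the torsor to the Henselization at $q \in D$, and glue it along $\varpi_q$ to the trivial torsor on $\gm$. The result is a torsor on $\aone_K$, which is trivial. So, for a suitable trivialization at $q$, the transition function is $\gamma_q(\varpi_q)$, where $\gamma_q: \gm \to \Gamma$ is a map over $K$ with $\gamma_q(1) = 1$.

By Step 1, the groups $H^*(\tilde E,\cA)^\flat$ are the kernel and cokernel of the map $\partial'$ whose component at $\tilde q \in \tilde D$ above $q$ is $n \mapsto \partial_{\tilde q}(\gamma_q(\varpi_q)\, n)$. For sections $z,e$ of $\gm$ and $m$ of $A_{-1}$, the expression $\gamma_q(z)([e]m) - [e]m$ vanishes if $z = 1$ or $e = 1$. By (M4) it equals $[z][e]\,\psi_q(m)$, for a homomorphism of sheaves $\psi_q: A_{-1} \to A_{-2}$ over $K$. Using \eqref{eqn:inverse}, we get $\partial' \partial^{-1} = 1 + \Theta$, where
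\[
\Theta(m)_{\tilde q} = \sum_l \partial_{\tilde q}([\varpi_q][e_l])\; \psi_q(\ell_l(m)), \qquad \partial_{\tilde q}([\varpi_q][e_l]) \in K_1^{MW}(k) = k^*.
\]

\smallskip
\noindent{\em Step 3: nilpotence.} Each component of $\Theta^r(m)$ is a sum of terms
\[
[c_1]\psi_{q_1}\bigl([c_2]\psi_{q_2}(\cdots [c_r]\psi_{q_r}(m') \cdots)\bigr),
\]
where $m' \in A_{-1}(K)$ and the $c_i$ lie in a fixed finite subset of $k^*$. If the $c_i$ are regarded as variables, this term is a pointed map $\gm^{\wedge r} \to A_{-1}$. By (M4), its value depends additively on the product $[c_1]\cdots[c_r] \in K_r^M(k)$. For large $r$, two of the $c_i$ coincide. Since $k$ is algebraically closed, $\{c,c\} = \{c,-1\} = 0$. Hence $\Theta$ is nilpotent and $\partial'$ is bijective.
\end{proof}

\subsection{Cyclic covers in families}
\label{ss:families}
Put $u_p = b^p/f_p(a) \in \cplx(a,b)$. Normalize $\pone_a \times \pone_{u_p}$ in $\cplx(a,b)$, and let $Y_p$ be the minimal resolution. This is a rational surface. The morphism $u_p: Y_p \to \pone$ is smooth over $\gm$, with fibers the curves $b^p = u_p f_p(a)$. The surface also contains the open subset
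\[
Y_p' = \{(a,b) \in \A^2 : f_p(a) \neq 0\}.
\]
Scaling $b$ to $0$ is a homotopy from the inclusion of $Y'_p$ to a map depending only on $a$. That map factors through $\aone$, since $Y_p$ is proper. Thus $Y_p' \hookrightarrow Y_p$ is connected to a constant map by a chain of $\aone$-homotopies.

Let $M_p$ be the total space of the line bundle $\O(\lfloor \frac1p \operatorname{div} a \rfloor)$ on $Y_p$. It carries the regular function $h_p(y) = ay^p$. Over $\gm$ the divisor of $a$ is divisible by $p$, so there $h_p$ vanishes only on the zero section.

\begin{prop}
\label{prop:family}
Let $B$ be a smooth $k$-scheme with a morphism to $\gm \subset \pone$. Let $\varphi$ be a function on $B$ with $d\varphi \neq 0$ at each of its zeros, and let $T \subset B$ be closed and nowhere dense. Let $\cA$ be a local system on $M_p \times_{\pone} B$ on whose fiber $p$ is invertible. Assume that, for every point $\beta \in B$, it is trivial on the curve $Y_p' \times_{\pone} \beta$ in the zero section. Then
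\[
\RG_T(M_p \times_{\pone} B,\cA) \longrightarrow \RG_T(\{h_p = \varphi\},\cA)
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
Put $N = Y_p \times_{\pone} B$ and $\tilde N = \{h_p = \varphi\}$. By (M1), $\cA$ comes from $N$, and the map in question is the pull-back along the cyclic cover $\tilde N \to N$. Filter by codimension of supports in $B$. We may then replace $B$ by its localization at a point $\beta$ of codimension $c \geq 1$, and $T$ by $\beta$.

Suppose $\varphi(\beta) \neq 0$. The normal bundle of $N_\beta$ is trivial, so by (M3) we must consider
\[
\RG(N_\beta,\cA_{-c}) \longrightarrow \RG(\tilde N_\beta,\cA_{-c}).
\]
Lemma \ref{lem:descent} allows us to adjoin $p$-th roots of $u_p(\beta)$ and $\varphi(\beta)$ to $k(\beta)$. The cover then becomes $\tilde E \to E$, and Proposition \ref{prop:isogeny} applies.

Suppose $\varphi(\beta) = 0$. The reduced fiber of $\tilde N$ then maps isomorphically to $N_\beta$. Locally on $N$, write $h_p = a'y^p$ with $a'$ a unit. The function $\varphi/a'$ is one of $c$ local parameters cutting out $N_\beta$, and $\tilde N$ is obtained by extracting its $p$-th root. The only nonzero local cohomology sheaves are in degree $c$, and are locally $A_{-c}$. The map between them is induced by the $p$-th power map of one factor of $\gm^{\wedge c}$. By (M4) it is multiplication by $p$, which is invertible.
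\end{proof}

\section{A rational variety fibered over the affine line}
\label{s:construction}
In this section we construct $W$. It is assembled from a fibration in tori $Z \to P$ and a rational variety $H$ with three morphisms to $P$. Lemma \ref{lem:contraction} contracts the fibers of $Z$. Lemma \ref{lem:position} and Proposition \ref{prop:rational} give the geometric properties of $W$.

\subsection{Norm one tori}
\label{ss:tori}
Let $F$ be a smooth projective $\mathfrak S_5$-equivariant toric compactification of the torus $\{z_1 \cdots z_5 = 1\} \subset \gm^5$. A separable monic quintic $\Phi(\lambda)$ defines an $\mathfrak S_5$-torsor, and hence a twist $F_\Phi$ of $F$. This twist compactifies the norm one torus of the \'etale algebra defined by $\Phi$. We use the following known facts.

\begin{thm}
\label{thm:tori}
\begin{itemize}
\item[i)] The $\mathfrak S_5$-lattice $\operatorname{Pic} F$ is a direct summand of a permutation lattice. Equivalently, every twist $F_\Phi$ over a field is retract rational \textup{\cite[Proposition 9.1]{CTS}}.
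\item[ii)] If $\Phi$ has Galois group $\mathfrak S_5$ over a field, then $F_\Phi$ is not stably rational over that field \textup{\cite{LeBruyn,Endo}}.
\end{itemize}
\end{thm}

For $c \in \A^5$ and $\kappa \in \aone$, put
\[
\Phi_\kappa = \lambda^5 - 1 + \kappa\,(c_1\lambda^4 + \cdots + c_5).
\]
Over the locus where $\Phi_\kappa$ is separable we have the family $F_{\Phi_\kappa}$. Extend it to a smooth complex variety $\mathscr F$, projective over $\A^5 \times \pone$. Choose a dense open subset $C \subset \A^5$ over which $\mathscr F \to \A^5$ is smooth and $\Phi_1$ is separable.

Let $R = \pone \times \pone \times {\mathbb P}^{15}$. We write $u_2,u_3$ for the coordinates on the first two factors, and regard $c_1,\ldots,c_5$ as five of the affine coordinates on the third. Let $R^\times$ be the open subset where $u_2,u_3 \in \gm$. Choose a very ample line bundle $\Lambda$ on $R$ with nonzero sections $\delta_0$ and $\delta$ such that
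\begin{itemize}
\item $\delta_0$ vanishes on $R \setminus R^\times$, and
\item the sections $\delta c_i$ are regular, and $c$ maps $\{\delta \neq 0\}$ into $C$.
\end{itemize}
Fix a large integer $n$; the requirements on $n$ appear in the proof of Lemma \ref{lem:strata}. Let $V$ denote the line bundle $\Lambda^{6n}$, and also its total space. Let $P = V \cup P_\infty$ be the $\pone$-bundle over $R$ that completes $V$. Define rational functions on $P_k$ by
\begin{equation}
\label{eqn:kappa}
x = \frac{\xi}{\delta^{6n}}, \qquad \kappa = \frac{\varepsilon x}{x^2 + \varepsilon x + \varepsilon^3},
\end{equation}
where $\xi$ is the tautological coordinate on $V$. The functions $\kappa c_i$ are regular near $P_\infty$ and vanish on it. Thus $\Phi_\kappa$ is defined and separable on an open neighborhood $P'$ of $P_\infty$.

\begin{lem}
\label{lem:model}
The family $F_{\Phi_\kappa} \to P'$ extends to a morphism $\pi: Z \to P$, where $Z$ is a smooth projective $k$-variety, such that the unit section extends to a section $e: P \to Z$.
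\end{lem}

\begin{proof}
After clearing denominators, $\Phi_\kappa$ is a monic polynomial whose variable takes values in a line bundle on $P$. The scheme $\tilde P$ of its ordered roots is finite and flat over $P$, and is an $\mathfrak S_5$-torsor over $P'$. The Weil restriction of $F$ along $\tilde P \to P$ is smooth and quasi-projective over $P$, and so is its $\mathfrak S_5$-fixed locus. This fixed locus restricts to $F_{\Phi_\kappa}$ over $P'$, and the constant map to $1 \in F$ is a section of it. Let $Z$ be a smooth compactification of the fixed locus that is projective over $P$.
\end{proof}

\begin{lem}
\label{lem:contraction}
\begin{itemize}
\item[i)] There are open subsets $P^\circ \subset P$ and $U \subset \pi^{-1}(P^\circ)$ such that $P^\circ$ meets $P_\infty$, $U$ contains $e(P^\circ)$, and $U \hookrightarrow Z$ is connected to $e\pi|_U$ by a chain of $\aone$-homotopies over $P$.
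\item[ii)] For every field $K/k$, every $z \in Z(K)$ is connected to $e\pi(z)$ by a chain of affine lines in the fiber of $\pi$.
\end{itemize}
\end{lem}

\begin{proof}
Twist the Cox presentation of $F$. We obtain a vector bundle $Q$ on $P'$, a closed subset $I \subset Q$ of codimension $\geq 2$ in each fiber, and a torsor $Q \setminus I \to F_{\Phi_\kappa}$ under a torus. By Theorem \ref{thm:tori}(i), this torus is a direct factor of a quasi-trivial torus. The torsor is therefore Zariski locally trivial.

Let $\zeta$ be the generic point of $P_\infty$, and choose a section $\rho$ of the torsor near $e(\zeta)$. Choose a section $q$ of $Q$ near $\zeta$ whose value at $\zeta$ is general. The projective line through $q(\zeta)$ and $\rho e(\zeta)$ then misses the closure of $I$. The same is true of the line through $q\pi(z)$ and $\rho(z)$ for $z$ in a neighborhood $U$ of $e(\zeta)$. Put $P^\circ = e^{-1}(U)$, and replace $U$ by its part over $P^\circ$. These lines give a homotopy from $U \hookrightarrow Z$ to the image of $q\pi$. Precomposing with $e\pi$ gives a homotopy from $e\pi$ to the same map. This proves (i).

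For (ii), lift $z$ to a $K[[\tau]]$-point of the smooth variety $Z$ whose generic point lies in $U$. This point and $e$ give two sections of the projective scheme $Z \times_P \Spec K[[\tau]]$. By (i), they are $R$-equivalent on the generic fiber. They are then $R$-equivalent on the special fiber, by specialization of $R$-equivalence (\cite{Kollar}; {\em cf.} \cite[Lemma 6.2.3]{AM}).
\end{proof}

\subsection{A family of cubic curves}
\label{ss:cubics}
Put $Y = Y_2 \times Y_3 \times {\mathbb P}^{15}$, which maps to $R$. The variety $M_0 = M_2 \times M_3 \times {\mathbb P}^{15}$ is a vector bundle of rank $2$ over $Y$, with the function $h = h_2 + h_3$. Let $\gm$ act on $M_2$ and $M_3$ with weights $3$ and $2$, so that $h$ has weight $6$.

Complete $M_0$ to a ${\mathbb P}^2$-bundle over $Y$, and take the closure of the graph of $h$ in the product of this bundle with $\aone_s$. Over $R^\times$ the closure is the family of Weierstrass cubics
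\[
h_2(y)\,y_0 + h_3(w) = s\,y_0^3.
\]
Its total space is smooth there, and the complement of $M_0$ is the section $y_0 = w = 0$. Let $M_0^+$ be an equivariant resolution of the closure that leaves the smooth locus unchanged.

Now twist $M_0 \subset M_0^+$ by the $\gm$-torsor on $R$ associated with $\Lambda^n$. We obtain smooth varieties $M \subset M^+$ and a projective morphism $h: M^+ \to V$. The variety $M$ is a vector bundle over $Y$, and $h$ vanishes on its zero section. Over $R^\times$ we have $M^+ \setminus M \cong Y \times_R V$.

Consider the smooth rational variety
\[
H^+ = \{(\mu,x_1,x_2,x_3) \in M^+ \times_R V \times_R V \times_R V : x_1 + x_2 + x_3 = h(\mu)\}.
\]
The group of triples of sections of $V$ with sum zero acts on it by translation. Let $H$ be a smooth projective equivariant compactification of $H^+$ on which the $x_j$ extend to morphisms $H \to P$. To get one, take the closure of $H^+$ in the product of $P \times P \times P$ with a compactification of $M^+$, and resolve equivariantly. Since $h$ is proper, $H^+$ is exactly the locus where all $x_j$ lie in $V$.

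\subsection{The family}
\label{ss:family}
The group $G = (SL_2 \times SL_2 \times SL_{16}) \ltimes H^0(R,V)$ acts on $P$ with two orbits, $V$ and $P_\infty$. Choose general elements $g_1,g_2,g_3 \in G(\cplx)$. Write $g_j$ as an element $\gamma_j$ of the first factor, followed by translation by a section $v_j$. Since $G(\cplx)$ is dense in $G_k$, we may also impose nonempty open conditions defined over $k$. Put $\delta_j = \gamma_j\delta$, and
\[
\sigma = (\delta_0\delta_1\delta_2\delta_3\,\sigma_1)^2 \in H^0(R,V),
\]
where $\sigma_1$ is a general section of $\Lambda^{3n-4}$.

\begin{defn}
\label{defn:family}
Let $S = (S_1,S_2,S_3)$ be a triple of $P$-schemes, with structure maps denoted by $\pi$. We let $W(S) \subset H \times \aone \times S_1 \times S_2 \times S_3$ be the scheme of points $(\eta,t,s_1,s_2,s_3)$ with
\[
x_1(\eta) = g_1\pi(s_1), \qquad x_2(\eta) = g_2\pi(s_2), \qquad x_3(\eta) + t\sigma = g_3\pi(s_3).
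\]
Its fiber over $t$ is $W_t(S)$. We put $W = W(Z,Z,Z)$ and $X_t = W_t(Z,Z,Z)$.
\end{defn}

Translating $\eta$ by $(-t\sigma,0,t\sigma)$ or $(0,-t\sigma,t\sigma)$ moves the term $t\sigma$ to either of the other two equations. Translations fix $P_\infty$ pointwise. This gives the first two of the following observations, and the third is obtained by solving for $t$.
\begin{itemize}
\item[{\bf (F1)}] If some $S_j$ equals $P$, then $W(S) \cong W_0(S) \times \aone$ over $\aone$.
\item[{\bf (F2)}] Each of the closed subsets $\{\sigma = 0\}$ and $\{x_j \in P_\infty\}$ of $W(S)$ is a product with $\aone$, by an isomorphism over $\aone$ that preserves $s_1,s_2,s_3$.
\item[{\bf (F3)}] The complement of these subsets is $M^+ \times_R B(S)$. Here $B(S)$ is the scheme of triples $(s_1,s_2,s_3)$ such that the points $g_j\pi(s_j)$ lie in $V$, over a common point of $\{\sigma \neq 0\} \subset R$. On this complement,
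\[
t\sigma = \textstyle\sum_j g_j\pi(s_j) - h(\mu).
\]
\end{itemize}
Call $(S,T)$ a {\em standard pair} if each $(S_j,T_j)$ is either $(Z,Z \setminus U)$ or $(P,P \setminus P^\circ)$.

\begin{lem}
\label{lem:position}
For every standard pair, $W(S)$ is smooth and $W(T)$ has codimension $\geq 3$ in it. For almost all $t$, the morphism $W(S) \to \aone$ is smooth along $W_t(S)$, and $W_t(T)$ has codimension $\geq 3$ in $W_t(S)$.
\end{lem}

\begin{proof}
The fiber over $0$ does not involve $\sigma$, and we apply Kleiman's transversality theorem \cite{Kleiman} to it. The action morphisms $G \times S_j \to P$ are smooth. Over $V$ this holds by transitivity, and near $P_\infty$ it holds because $S_j \to P$ is smooth. So $W_0(S)$ is a transverse fiber product for general $g_j$. The subset $T_j$ has positive codimension both in $S_j$ and in the irreducible divisor $\pi^{-1}(P_\infty)$. Counting dimensions on each orbit shows that $W_0(T)$ has codimension $\geq 3$. By properness, both statements persist for almost all $t$.

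On the open subset (F3), the assertions about $W(S)$ and $W(T)$ follow from Kleiman's theorem on $R$, since the $\gamma_j$ are general. Along the subsets (F2), the bound on codimension follows from the case $t = 0$. Since $\sigma$ is a square, the equations of $W(S)$ agree to first order along $\{\sigma = 0\}$ with those of $W_0(S) \times \aone$, so $W(S)$ is smooth there. Near $\{x_j \in P_\infty\}$, the scheme $W(S)$ is smooth over the scheme obtained by replacing $S_j$ by $P$. The latter is smooth by (F1).
\end{proof}

From now on, $t$ denotes a value for which Lemma \ref{lem:position} holds.

\begin{prop}
\label{prop:rational}
The schemes $W$ and $X_t$ are $\aone$-connected. The variety $X_t$ is retract rational of dimension $35$, and $W$ is rational.
\end{prop}

\begin{proof}
By Lemma \ref{lem:contraction}(ii), each field-valued point of $X_t$ is connected by affine lines to a point of the section $W_t(P,P,P) = H$. For $W$, the section is $H \times \aone$. Since $H$ is smooth, projective and rational, the first assertion follows from \cite[Theorem 2.3.6 and Proposition 2.2.7]{AM}.

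We have $\dim H = 23$, and the generic fiber of $X_t \to H$ is a product of three twists of $F$. It is retract rational by Theorem \ref{thm:tori}(i). Since $H$ is rational, $X_t$ is retract rational.

The three general linear projections $c \circ \gamma_j^{-1}$ define a birational map ${\mathbb P}^{15} \dashrightarrow (\A^5)^3$. By (F3), $W$ is therefore birational to $Y_2 \times Y_3 \times \A^2 \times Z_1^3$, where $Z_1$ is the total space of the norm one torus of $\Phi_{\kappa(x)}$ over the space of pairs $(x,c)$. For general $x$, we can use the coefficients of $\Phi = \Phi_{\kappa(x)}$ as coordinates in place of $c$. So $Z_1$ is birational to the product of $\aone$ with the space of pairs $(\Phi,z)$, where $z \in k[\lambda]/(\Phi)$ has norm one. A general such pair is equivalent to the following data: the characteristic polynomial of $z$, which has constant term $-1$, and the expression of $\lambda$ as a polynomial of degree $\leq 4$ in $z$. These data form an affine space $\A^9$.
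\end{proof}

\section{The $h$-cobordism property}
\label{s:cobordism}
The goal of this section is Theorem \ref{thm:cobordism}. We first reduce it to a statement about torsors and cohomology. We then prove a version of that statement with supports, and finally remove the supports by using Lemma \ref{lem:contraction} and (F1).

\subsection{Reduction to torsors and local systems}
\begin{thm}
\label{thm:cobordism}
The inclusion $X_t \hookrightarrow W$ is an $\aone$-weak equivalence.
\end{thm}

By a {\em test functor} we mean one of the following contravariant functors $\cT$ on smooth $k$-schemes equipped with a morphism to $W$:
\begin{itemize}
\item[a)] the groupoid of $\Gamma$-torsors, for a strongly $\aone$-invariant sheaf of groups $\Gamma$;
\item[b)] the complex $\RG(-,\cA)$, for a local system $\cA$ on $W$.
\end{itemize}
Test functors satisfy Zariski descent, and they are $\aone$-invariant by (M1).

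\begin{prop}
\label{prop:test}
For every test functor, $\cT(W) \to \cT(X_t)$ is an equivalence.
\end{prop}

\begin{proof}[Proof of \textup{Theorem \ref{thm:cobordism}}]
Both spaces are $\aone$-connected by Proposition \ref{prop:rational}. Pointed maps from either space to $B\Gamma$ are thus homomorphisms from its $\aone$-fundamental group to $\Gamma$. These fundamental groups are strongly $\aone$-invariant, so case (a) of Proposition \ref{prop:test} shows that they coincide. Call the common group $\Pi$.

Let $\mathcal Y$ be the $\aone$-localization of $X_t$ or of $W$. By (M5), $\mathcal Y \to B\Pi$ is the limit of a tower of twisted principal fibrations, whose fibers are Eilenberg--MacLane spaces of strictly $\aone$-invariant $\Pi$-modules. Case (b) and induction on the tower show that
\[
\operatorname{Map}_{B\Pi}(W,\mathcal Y) \longrightarrow \operatorname{Map}_{B\Pi}(X_t,\mathcal Y)
\]
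is an equivalence. The theorem follows by the Yoneda lemma.
\end{proof}

\subsection{Cohomology with supports}
For a standard pair, the section $e$ gives a morphism $W(S) \to W$.

\begin{lem}
\label{lem:supports}
For every standard pair and every local system $\cA$ on $W$, the map
\[
\RG_{W(T)}(W(S),\cA) \longrightarrow \RG_{W_t(T)}(W_t(S),\cA)
\]
is a quasi-isomorphism.
\end{lem}

\begin{proof}
\noindent{\em Step 1: the boundary.} Consider the complement of $M \times_R B(S)$ in $W(S)$. It consists of the subsets (F2) and of
\[
(M^+ \setminus M) \times_R B(S) \cong (Y \times_R B(S)) \times \aone.
\]
All of these product structures preserve the coordinates $s_j$. The intersection of the complement with $W(T)$ therefore has a finite filtration by closed subsets, whose successive differences are isomorphic over $\aone$ to products $N \times \aone$ with $N$ smooth. Each of them is transverse to $W_t(S)$. By (M3) and (M1), each contributes a quasi-isomorphism. So we may replace $W(S)$ by $M \times_R B(S)$.

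\smallskip
\noindent{\em Step 2: two cyclic covers.} We will prove the assertion over every open subset of $B(S)$ on which $\Lambda$ is trivial; this suffices by Zariski descent. Over such a subset, $W_t(S)$ is the hypersurface $h_2 + h_3 = \varphi_0$, where $\varphi_0$ is a function on $B(S)$. The support is the preimage of a nowhere dense closed subset of $B(S)$.

It is enough to prove the assertion after inverting $2$, and after inverting $3$. Cohomology commutes with these localizations. So let $\{p,p'\} = \{2,3\}$, and assume that $p$ is invertible on $\cA$. We apply Proposition \ref{prop:family} with
\[
B = M_{p'} \times_{\pone} B(S), \qquad \varphi = \varphi_0 - h_{p'}.
\]
The scheme $B$ is smooth because $W(S)$ is. The condition on $d\varphi$ holds because $W(S) \to \aone$ is smooth along $W_t(S)$. It remains to check that $\cA$ is trivial on the curves $Y_p' \times_{\pone} \beta$.

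\smallskip
\noindent{\em Step 3: a null-homotopy.} We deform the map from such a curve to $M \times_R B(Z,Z,Z) \subset W$, working over $k(\beta)$. First, scale the fiber coordinate of $M_{p'}$ to zero. Next, use Lemma \ref{lem:contraction}(ii) to move the three points of $Z$ into the section $e$. Then move them within $e$, over a fixed point of $R$, until their images under the maps $g_j\pi$ lie in the zero section of $V$.

The resulting map is the restriction to our curve of a morphism $Y \to W$ defined on all of $Y$. Indeed, this morphism is given by the zero section of $M$, by $x_1 = x_2 = x_3 = 0$ and $t = 0$, and by the section $e$ in each factor $Z$. Since $Y_p' \hookrightarrow Y_p$ is null-homotopic (\S \ref{ss:families}), our map is null-homotopic. By (M1), $\cA$ is trivial on the curve.
\end{proof}

\subsection{Removing the supports}
\begin{proof}[Proof of \textup{Proposition \ref{prop:test}}]
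Fix a test functor $\cT$. We work with schemes over $Z$ that, as $P$-schemes, are open subsets of $Z$ or $P$, or products of these with $\aone$. The corresponding schemes $W(S)$ and $W_t(S)$ are smooth and map to $W$.

Three morphisms $i_j: S_j' \to S_j$ over $Z$ determine a three-dimensional cube of schemes $W(\cdot)$. Including the fibers $W_t(\cdot)$ gives a four-dimensional cube. Call $(i_1,i_2,i_3)$ {\em good} if $\cT$ takes this cube to a homotopy Cartesian cube.

\smallskip
\noindent{\em Step 1.} Suppose that each $i_j$ is one of the open immersions $U \hookrightarrow Z$ and $P^\circ \hookrightarrow P$. By Zariski descent, the triple is good if and only if the square
\[
\begin{array}{ccc}
\cT(W(S)) & \longrightarrow & \cT(W(S) \setminus W(T)) \\
\downarrow & & \downarrow \\
\cT(W_t(S)) & \longrightarrow & \cT(W_t(S) \setminus W_t(T))
\end{array}
\]
is homotopy Cartesian. In case (a), both horizontal maps are equivalences by Lemmas \ref{lem:position} and \ref{lem:codimthree}. In case (b), the assertion is Lemma \ref{lem:supports}. So these triples are good.

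\smallskip
\noindent{\em Step 2.} Fix two of the three morphisms, and consider the class $\mathscr C$ of morphisms that complete them to a good triple. Taking homotopy limits in the other three directions of the cube gives a natural transformation $\cT_1 \to \cT_2$ of $\aone$-invariant functors of the remaining variable. A morphism $S' \to S$ lies in $\mathscr C$ exactly when its naturality square is homotopy Cartesian. It follows that
\begin{itemize}
\item $\mathscr C$ is closed under retracts;
\item if $i$ and $i' \circ i$ lie in $\mathscr C$, then so does $i'$;
\item for a $P$-morphism $S' \times \aone \to Z$, the restriction to $S' \times \{0\}$ lies in $\mathscr C$ if and only if the restriction to $S' \times \{1\}$ does.
\end{itemize}
For the last property, both conditions are equivalent to membership of $S' \times \aone \to Z$ itself.

Suppose that $\mathscr C$ contains $U \hookrightarrow Z$ and $P^\circ \hookrightarrow P$. By Lemma \ref{lem:contraction}(i), it contains $e\pi: U \to Z$. It then contains the retract $e|_{P^\circ}: P^\circ \to Z$. By the second property, it contains $e: P \to Z$.

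\smallskip
\noindent{\em Step 3.} Starting from Step 1 and applying Step 2 in one variable after another, we find that $(e,e,e)$ is good. At every vertex $S \neq (Z,Z,Z)$ of the corresponding three-dimensional cube, the map $\cT(W(S)) \to \cT(W_t(S))$ is an equivalence by (F1). Since the four-dimensional cube is homotopy Cartesian, this map is also an equivalence at $(Z,Z,Z)$.
\end{proof}

\section{Degeneration and stable birational types}
\label{s:volume}
In this section we let $\varepsilon$ tend to zero. Lemma \ref{lem:strata} describes a family of varieties $\Sigma_t$ that are not uniruled, and Lemma \ref{lem:semistable} gives a semistable model of $Z$. We then show that $\Sigma_t$ occurs in the volume of $X_t$, which proves Theorem \ref{thm:variation}.

\subsection{A varying stratum}
For $t \in \cplx$, put $\nu_t = v_1 + v_2 + v_3 - t\sigma \in H^0(R,V)$. Define projective complex schemes
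\[
\Sigma_t = \{h = \nu_t\} \subset M^+, \qquad \Delta_t = \{\nu_t = 0\} \subset R.
\]
The section $\nu_0$ is general. By Bertini's theorem, for almost all $t$ both are smooth and irreducible. The generic fiber of $\Sigma_t \to R$ is geometrically irreducible.

\begin{lem}
\label{lem:strata}
For almost all $t$, the variety $\Sigma_t$ is not uniruled. Each birational class contains $\Sigma_t$ for at most countably many $t$.
\end{lem}

\begin{proof}
\noindent{\em Step 1: pluricanonical forms.} Over $R^\times$, \'etale locally on $Y$, there are fiber coordinates $y,w$ on $M_0$ with $h = y^2 + w^3$. They are unique up to $\mu_2 \times \mu_3$. Wedge $dw/y$ with the forms $da/b^{p-1}$ on the fibers of $Y_2$ and $Y_3$, and take the sixth power. We obtain a rational section of $6K_{M_0^+/R \times \aone}$ that has weight $-6$, and has neither zeros nor poles over $R^\times$. Its poles are bounded by $N \operatorname{div}\delta_0$, for some $N$ independent of $n$.

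After twisting by $\Lambda^n$ and restricting to $\Sigma_t$, we find that $6K_{\Sigma_t}$ is linearly equivalent to the sum of the pull-back of $6K_R + (6n - N)\Lambda$ and an effective divisor supported over $\{\delta_0 = 0\}$. For large $n$, the first summand is base point free. So $\Sigma_t$ has pluricanonical forms without common zero outside $\{\delta_0 = 0\}$. In particular, it is not uniruled.

\smallskip
\noindent{\em Step 2: recovering $\Delta_t$.} Let $\Xi_t \subset \Sigma_t$ be the closure of the preimage of $\Delta_t \cap R^\times$. It is a prime divisor, fibered in cuspidal cubics over a family of abelian surfaces over $\Delta_t$.

Suppose that uncountably many $\Sigma_t$ are birational to one smooth projective variety $\Sigma$. By Step 1, some pluricanonical form does not vanish along $\Xi_t$, so the birational map to $\Sigma$ does not contract $\Xi_t$. A variety that is not uniruled contains only countably many uniruled divisors, since each is swept out by one of the countably many components of $\operatorname{Hom}(\pone,\Sigma)$. Hence uncountably many $\Xi_t$ are birational to each other.

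For large $n$, the canonical bundle of $\Delta_t$ is ample. Subvarieties through a very general point of $\Delta_t$ are then of general type. Those of positive dimension cannot be dominated by a variety ruled over an abelian surface. So the birational maps between the $\Xi_t$ descend to birational maps between the $\Delta_t$. These are isomorphisms, as the $\Delta_t$ are canonical models. The relevant scheme of isomorphisms has finite type over the $t$-line and therefore dominates it. Thus the Kodaira--Spencer class of the pencil $(\Delta_t)$ vanishes for general $t$.

\smallskip
\noindent{\em Step 3: the pencil varies.} For large $n$ we have $H^1(R,T_R \otimes V^{-1}) = 0$. The Kodaira--Spencer class at $t$ then vanishes only if $\sigma$ lies in the subspace $J_t \subset H^0(R,V)$ spanned by $\nu_t$ and its images under the Lie algebra of $SL_2 \times SL_2 \times SL_{16}$. For smooth $\Delta_t$, which has no vector fields, $\dim J_t = 1 + \dim \operatorname{Aut} R$. For large $n$, the possible sections $\sigma$ form a variety of larger dimension. So $\sigma \notin J_0$ for general $\sigma_1$, and then $\sigma \notin J_t$ for almost all $t$. This contradicts Step 2.
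\end{proof}

\subsection{A semistable model}
\begin{lem}
\label{lem:semistable}
There is a proper strictly semistable $\mathfrak o$-scheme $\mathscr Z$ with a morphism to $P_{\mathfrak o}$, which agrees with $F_{\Phi_\kappa}$ over a neighborhood of $P_\infty$, and whose generic fiber is birational to $Z$. The strata of its special fiber are of three kinds:
\begin{itemize}
\item[i)] one component, which is isomorphic to $F \times P$ over a neighborhood of $P_\infty$;
\item[ii)] strata lying over $\{\delta = 0\} \subset R$;
\item[iii)] strata mapping onto the zero section $R \subset P$, with geometrically irreducible generic fibers.
\end{itemize}
The stable birational classes over $\cplx(R)$ of the generic fibers in \textup{(iii)} add up to $[F] + [F_{\Phi_1}]$ modulo $2$.
\end{lem}

\begin{proof}
Regard $\varepsilon$ as a coordinate on a complex affine line. Blow up $\pone_x \times \aone_\varepsilon$ at the origin, and then at the point $x/\varepsilon = 0$ of the exceptional curve. The special fiber of the resulting surface $\mathscr B$ is a chain of three lines, with coordinates $x$, $x' = x/\varepsilon$ and $x'' = x/\varepsilon^2$. The function $\kappa$ of \eqref{eqn:kappa} extends to a morphism $\mathscr B \to \pone$. Its restrictions to the three lines are
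\[
0, \qquad \frac{1}{x' + 1}, \qquad \frac{x''}{x'' + 1}.
\]
Its values at the two nodes are $0$ and $1$.

Pull back $\mathscr F \to \A^5 \times \pone$ to $\{\delta \neq 0\} \times \mathscr B$ along $(c,\kappa)$. By the choice of $C$, the variety $\mathscr F$ is smooth over $C$, and it is smooth over $C \times \pone$ near $\kappa = 0$ and $\kappa = 1$. So the pull-back is strictly semistable near $\varepsilon = 0$. Its special fiber has three components: a trivial $F$-bundle over the first line, and two copies of the pull-back of $\mathscr F$. The two double loci have generic fibers $F$ and $F_{\Phi_1}$ over $R$.

Glue this family to $F_{\Phi_\kappa}$ over a neighborhood of $P_\infty \times \aone$. Compactify over $P \times \aone$, and resolve so that the special fiber has strict normal crossings. Near $\varepsilon = 0$ this can be done without changing the part already constructed, so all new strata lie over $\{\delta = 0\}$.

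Finally, apply semistable reduction \cite{KKMS}. It consists of a normalized base change and a toroidal modification, so each new stratum maps onto an old one. Over $\{\delta \neq 0\}$, it inserts a chain of $\pone$-bundles at each double locus. This replaces the double locus by an odd number of strata stably birational to it over $R$. The two copies of $\mathscr F$ cancel modulo $2$.
\end{proof}

\subsection{The volume}
Write $\Z[\mathrm{SB}_K]$ for the free abelian group on the stable birational classes of $K$-varieties. We use the following results.

\begin{thm}
\label{thm:volume}
\begin{itemize}
\item[i)] There is a homomorphism $\Vol: \Z[\mathrm{SB}_k] \to \Z[\mathrm{SB}_{\cplx}]$ such that, for every proper strictly toroidal $\mathfrak o$-scheme $\mathscr X$ with smooth generic fiber,
\[
\Vol[\mathscr X_k] = \sum_O (-1)^{\operatorname{codim} O}[O],
\]
where $O$ runs through the strata of the special fiber \textup{\cite{NS}, \cite[Theorem 2.3]{NO}}.
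\item[ii)] For two smooth proper families over a Noetherian base of characteristic $0$, the locus where the geometric fibers are stably birational is a countable union of closed subsets \textup{\cite[Theorem 4.1.4]{NS}}.
\end{itemize}
\end{thm}

\begin{thm}
\label{thm:variation}
Each stable birational class over $k$ contains $X_t$ for at most countably many $t \in k$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:volume}(ii), it suffices to show that the smooth fibers are not all stably birational. We consider only values $t \in \cplx$.

\smallskip
\noindent{\em Step 1: a toroidal model.} Form $\mathscr X_t = W_t(\mathscr Z,\mathscr Z,\mathscr Z)$, taking products over $\mathfrak o$. We apply Kleiman's theorem as in Lemma \ref{lem:position}. For general $g_j$, for $t = 0$, and hence for almost all $t$, the fiber product $W_t(O_1,O_2,O_3)$ is transverse for all strata $O_1,O_2,O_3$ of $\mathscr Z$. Suppose we prescribe in advance a dense open subset of each stratum, containing the part over $P_\infty$. We can then also arrange that every component of this fiber product meets the product of the prescribed subsets. The same applies when some $O_j$ are replaced by $P$, and to the generic fiber. In particular, the generic fiber of $\mathscr X_t$ is smooth and birational to $X_t$.

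The product of $H$ with three copies of $\mathscr Z$ over $\mathfrak o$ is strictly toroidal \cite[Example 2.2]{NO}. Inside it, $\mathscr X_t$ is cut out by equations whose differentials are independent on every stratum. Thus $\mathscr X_t$ is smooth over the same toric charts, and is strictly toroidal. Its strata are the components of the schemes $W_t(O_1,O_2,O_3)$.

\smallskip
\noindent{\em Step 2: the terms of the volume.} Suppose that some $O_j$ is of kind (ii). Then $\sigma$ vanishes on the fiber product, because it is divisible by $\delta_j$. So this term does not depend on $t$.

Suppose that some $O_j$ is of kind (i). Then we can replace $O_j$ by $P$ without changing stable birational classes. This term does not depend on $t$ either, by (F1).

If all $O_j$ are of kind (iii), the equations of Definition \ref{defn:family} become $x_1 = v_1$, $x_2 = v_2$ and $x_3 = v_3 - t\sigma$. The fiber product is then
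\[
\Sigma_t \times_R \gamma_1 O_1 \times_R \gamma_2 O_2 \times_R \gamma_3 O_3.
\]
It is irreducible by Step 1. Let $F_j$ be the translate by $\gamma_j$ of the $\cplx(R)$-variety $F_{\Phi_1}$. For $J \subset \{1,2,3\}$, let $\Sigma_{t,J}$ be a complex variety over $\Sigma_t$ whose generic fiber is the base change of $\prod_{j \in J} F_j$. Lemma \ref{lem:semistable} gives
\begin{equation}
\label{eqn:volume}
\Vol[X_t] \equiv \alpha + \sum_{J \subset \{1,2,3\}} [\Sigma_{t,J}] \pmod 2,
\end{equation}
where $\alpha$ is independent of $t$, and $\Sigma_{t,\emptyset} = \Sigma_t$.

\smallskip
\noindent{\em Step 3: no cancellation.} Suppose that $[\Sigma_{t,J}] = [\Sigma_t]$ for some $J \neq \emptyset$. Since $\Sigma_t$ is not uniruled, it is the base of the maximal rationally connected fibration on both sides, also after multiplying by projective spaces. A stable birational equivalence therefore covers a birational automorphism of $\Sigma_t$. It follows that $\prod_{j \in J} F_j$ is stably rational over $L = \cplx(\Sigma_t)$.

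The coefficients of the three quintics defining the $F_j$ are birational coordinates on ${\mathbb P}^{15}$, and $\cplx(R)$ is algebraically closed in $L$. So the quintics have joint Galois group $\mathfrak S_5^3$ over $L$. Pick $j \in J$, and pass to the splitting field of the other two quintics. There $F_j$ is stably rational, and its quintic still has Galois group $\mathfrak S_5$. This contradicts Theorem \ref{thm:tori}(ii).

Stably birational varieties that are not uniruled are birational. By Lemma \ref{lem:strata}, the class $[\Sigma_t]$ therefore occurs in $\alpha$ for at most countably many $t$. For the remaining $t$, it occurs in $\Vol[X_t]$ with odd coefficient, by \eqref{eqn:volume}. These classes $[\Sigma_t]$ are uncountably many, while each volume is a finite sum. So $\Vol[X_t]$ is not constant.
\end{proof}

Proposition \ref{prop:rational} and Theorems \ref{thm:cobordism} and \ref{thm:variation} prove Theorem \ref{thm:main} over $k$, and hence over $\cplx$.

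\appendix
\section{Strongly and strictly $\aone$-invariant sheaves}
\label{s:sheaves}
This appendix collects the foundational results that we use. Proofs can be found in \cite[Chapters 2--6 and Appendix B]{Morel}; see also \cite{Bachmann}. All schemes are essentially smooth over $k$.

\subsection{Local systems}
Let $\Gamma$ be a strongly $\aone$-invariant sheaf of groups acting on a strictly $\aone$-invariant sheaf $A$. A {\em local system} $\cA$ on $S$, with structure group $\Gamma$ and fiber $A$, is the twist of $A$ by a $\Gamma$-torsor on $S$. We say that $\cA$ is {\em trivial} on a scheme over $S$ if the torsor is trivial there. The contraction $A_{-1}$ is the sheaf of pointed maps $\gm \to A$. Iterating and twisting gives local systems $\cA_{-c}$.

\begin{itemize}
\item[{\bf (M1)}] Pull-back to a vector bundle is an equivalence on $\Gamma$-torsors, and an isomorphism on cohomology of local systems. In particular, torsors on $\aone_S$ are trivial when $S$ is Henselian local.
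\item[{\bf (M2)}] The sheaf $\Gamma$ is unramified. In particular, $\Gamma(S) = \Gamma(S \setminus T)$ if $T$ has codimension $\geq 2$.
\item[{\bf (M3)}] If $T \subset S$ is smooth of codimension $c$, with normal bundle $\mathcal N$, then
\[
\RG_T(S,\cA) \simeq \RG(T,\cA_{-c}(\det \mathcal N))[-c],
\]
compatibly with transverse pull-back. Here $\cA_{-c}(\det \mathcal N)$ is a local system with structure group $\Gamma \times \gm$. (The statement for local systems follows from the untwisted computation of local cohomology sheaves.)
\item[{\bf (M4)}] There are pairings $K_r^{MW} \times A_{-r} \to A$, compatible with residues. Every pointed map $\gm^{\wedge r} \to A$ over $S$ has the form $(z_1,\ldots,z_r) \mapsto [z_1]\cdots[z_r]\,m$ for a unique $m \in A_{-r}(S)$. Since $k$ is algebraically closed, we have $\langle c \rangle = 1$ for $c \in k^*$, $[z^p] = p[z]$, and $K_r^{MW}(k) = K_r^M(k)$ for $r \geq 1$.
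\item[{\bf (M5)}] For a pointed connected $\aone$-local space, $\pi_1$ is strongly $\aone$-invariant and $\pi_i$ is strictly $\aone$-invariant for $i \geq 2$. The space is the limit of its Postnikov tower, whose stages are twisted principal fibrations over $B\pi_1$.
\end{itemize}

\subsection{Torsors in codimension three}
The following lemma is a variant of the excision theorem of Asok and Doran \cite{AD}. It needs no connectedness hypothesis.

\begin{lem}
\label{lem:codimthree}
If $T \subset S$ is closed of codimension $\geq 3$, then restriction of $\Gamma$-torsors from $S$ to $S \setminus T$ is an equivalence of groupoids.
\end{lem}

\begin{proof}
Restriction is fully faithful by (M2), so extension of a torsor is a local question. By Noetherian induction, we may assume that $S$ is the Henselization of $\A^d_K$ at the origin, with $d \geq 3$, and that $T = \{0\}$.

A torsor on $S \setminus 0$ is trivial outside some divisor $D$. Let $S_1$ be the Henselization of $\A^{d-1}_K$ at the origin. After a linear change of coordinates, Weierstrass preparation shows that $D$ is finite over $S_1$, and that $S \to \pone_{S_1}$ is a pro-Nisnevich neighborhood of $D$. Gluing with the trivial torsor outside $D$, we see that our torsor comes from $\pone_{S_1} \setminus 0$.

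This scheme is covered by $(\pone \setminus 0) \times S_1$ and $\aone \times (S_1 \setminus 0)$. By (M1), the torsor is trivial on the first piece. On the second, it is the pull-back of its restriction to $\{1\} \times (S_1 \setminus 0)$, and so is trivial too. The transition function is defined on $\gm \times (S_1 \setminus 0)$. It extends to $\gm \times S_1$ by (M2), since $d - 1 \geq 2$. Hence the torsor extends.
\end{proof}

\section{The order of choices}
\label{s:choices}
Each item below depends only on those before it.
\begin{enumerate}
\item The varieties $Y_p$, $M_0^+$ and $\mathscr F$, the open set $C$, and the line bundle $\Lambda$ with its sections $\delta_0$ and $\delta$.
\item The large integer $n$, which determines $V$, $P$ and $M^+$.
\item The varieties $H$ and $Z$, the open sets $U$ and $P^\circ$, and the model $\mathscr Z$.
\item The general elements $g_1,g_2,g_3$. The conditions imposed on them concern only the fibers over $t = 0$ and fiber products over $R$, so they do not involve $\sigma$.
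\item The general section $\sigma_1$, which determines $\sigma$ and $W$.
\item The parameter $t$, outside a finite set.
\end{enumerate}

\begin{footnotesize}
\begin{thebibliography}{CKSW26}

\bibitem[Aso13]{Asok} A. Asok. Birational invariants and $\aone$-connectedness. {\em J. Reine Angew. Math.} 681 (2013).

\bibitem[AD09]{AD} A. Asok and B. Doran. $\aone$-homotopy groups, excision, and solvable quotients. {\em Adv. Math.} 221 (2009).

\bibitem[AKW17]{AKW} A. Asok, S. Kebekus and M. Wendt. Comparing $\aone$-$h$-cobordism and $\aone$-weak equivalence. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} 17 (2017).

\bibitem[AM11]{AM} A. Asok and F. Morel. Smooth varieties up to $\aone$-homotopy and algebraic $h$-cobordisms. {\em Adv. Math.} 227 (2011), 1990--2058.

\bibitem[Bac24]{Bachmann} T. Bachmann. Strongly $\aone$-invariant sheaves (after F. Morel). arXiv:2406.11526.

\bibitem[CTS87]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc. Principal homogeneous spaces under flasque tori: applications. {\em J. Algebra} 106 (1987).

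\bibitem[CK26]{CK} M. Corr\^ea and J. Koll\'ar. Homology fiber bundles of varieties, that are not topological fiber bundles. arXiv:2607.05603.

\bibitem[CKSW26]{CKSW} M. Corr\^ea, J. Koll\'ar, S. Schreieder and B. Wang. Invisible singularities in complex algebraic geometry. arXiv:2608.10973.

\bibitem[End11]{Endo} S. Endo. The rationality problem for norm one tori. {\em Nagoya Math. J.} 202 (2011).

\bibitem[FL26]{FL} E. Fiammengo and M. L\"uders. Stably $\aone$-connected varieties that are not $\aone$-connected. arXiv:2612.25123.

\bibitem[GLX26]{GLX} T. Gong, J. Liang and S. Xu. Retract rational complex varieties that are not stably rational. arXiv:2612.20331.

\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat. {\em Toroidal embeddings I}. Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kle74]{Kleiman} S. Kleiman. The transversality of a general translate. {\em Compositio Math.} 28 (1974).

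\bibitem[Kol04]{Kollar} J. Koll\'ar. Specialization of zero cycles. {\em Publ. Res. Inst. Math. Sci.} 40 (2004).

\bibitem[LL03]{LL} M. Larsen and V. Lunts. Motivic measures and stable birational geometry. {\em Mosc. Math. J.} 3 (2003), 85--95.

\bibitem[LB95]{LeBruyn} L. Le Bruyn. Generic norm one tori. {\em Nieuw Arch. Wisk.} (4) 13 (1995).

\bibitem[Mor12]{Morel} F. Morel. {\em $\aone$-algebraic topology over a field}. Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV99]{MV} F. Morel and V. Voevodsky. $\aone$-homotopy theory of schemes. {\em Publ. Math. IH\'ES} 90 (1999).

\bibitem[NO22]{NO} J. Nicaise and J. C. Ottem. Tropical degenerations and stable rationality. {\em Duke Math. J.} 171 (2022). Numbering as in arXiv:1911.06138.

\bibitem[NS19]{NS} J. Nicaise and E. Shinder. The motivic nearby fiber and degeneration of stable rationality. {\em Invent. Math.} 217 (2019), 377--413.

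\bibitem[Shi19]{Shinder} E. Shinder, with an appendix by C. Voisin. Variation of stable birational types of hypersurfaces. arXiv:1903.02111.

\end{thebibliography}
\end{footnotesize}
\end{document}
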